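\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Finding Directed Cycles with Sublinearly Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\maketitle

\begin{abstract}
Testing whether a bounded-degree digraph with $n$ vertices is acyclic, by querying vertices for their in- and out-neighbours, requires $\Omega(n^{1/3})$ queries (proved by Bender and Ron). We answer the question of whether $o(n)$ queries suffice. They do, even with one-sided error: if at least $\e n$ edges must be deleted to make the digraph acyclic, then a directed cycle can be found with $o(n)$ queries.

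The same proof shows that the satisfiability of bounded-degree 2-CNF formulas can be tested with $o(n)$ queries. Following Montgomery's construction of logarithmically-small minors, we expand very many sets to a moderate size and use the pattern in which they intersect.
\end{abstract}

\section{Introduction}
A digraph with $n$ vertices is \emph{$\e$-far from acyclic} if at least $\e n$ of its edges must be deleted to destroy every directed cycle. A depth-first search will find a cycle in such a digraph, but may read a constant proportion of it first. We ask whether a cycle can be found while reading almost none of it. We work in the bounded-degree model of Goldreich and Ron~\cite{GR02}, in its bidirectional form. That is, each vertex meets at most $d$ edges, and an algorithm which knows the vertex set may \emph{query} a vertex to learn its in- and out-neighbours. Only the queries are counted.

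For undirected graphs such questions are well understood. Goldreich and Ron~\cite{GR99} used collisions between random walks to find an odd cycle, in any graph which is far from bipartite, with $\sqrt n(\log n)^{O(1)}$ queries. Czumaj, Goldreich, Ron, Seshadhri, Shapira and Sohler~\cite{CGRSSS} obtained the same bound for finding a cycle in a graph which is far from a forest, and Kumar, Seshadhri and Stolman~\cite{KSS} obtained $n^{1/2+o(1)}$ for any fixed minor.

Directed acyclicity was first tested by Bender and Ron~\cite{BR}. They showed that a constant number of queries suffices in the model for dense digraphs, but that $\Omega(n^{1/3})$ are needed in the bounded-degree model, even to distinguish the acyclic digraphs from the $\e$-far ones with two-sided error. Chen, Randolph, Servedio and Sun~\cite{CRSS} showed that finding a cycle takes $n^{5/9-o(1)}$ queries if only out-neighbours are revealed. The lack of any sublinear upper bound in the bidirectional model was raised as an open problem by Ron~\cite{Ron}, and to our knowledge none has been given since, with either kind of error. We give one here.

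\begin{theorem}\label{cycles}
Let $\e>0$ and $d\geq 2$. There is a randomised algorithm making $o_{\e,d}(n)$ queries which, given a digraph with $n$ vertices and maximum degree at most $d$ that is $\e$-far from acyclic, finds a directed cycle with probability at least $2/3$.
\end{theorem}

By rejecting exactly when a cycle is found, we get a tester for acyclicity with one-sided error. The saving over $n$ grows very slowly, and we make no claim about the running time.

A related problem is to test whether a formula is satisfiable, where querying a variable reveals the clauses containing it. Bogdanov, Obata and Trevisan~\cite{BOT} showed that this needs $\Omega(n)$ queries for 3-SAT, and Fei~\cite{Fei} extended this to all constraint satisfaction problems of unbounded width. These results do not cover 2-SAT, which includes bipartiteness as a special case, and for which we know of no previous sublinear bound.

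\begin{theorem}\label{twosat}
Let $\e>0$ and $d\geq 2$. There is a randomised algorithm making $o_{\e,d}(n)$ queries with the following property. Given a 2-CNF formula on $n$ variables, each in at most $d$ clauses, for which every assignment violates at least $\e n$ clauses, it finds an unsatisfiable set of clauses with probability at least $2/3$.
\end{theorem}

Both theorems are cases of one result. Suppose a digraph $G$ comes with some \emph{marked pairs} of distinct vertices, each vertex being in at most $d$ of them, and that a query also reveals the marked pairs containing the vertex. A \emph{witness} is a closed directed walk through both vertices of a marked pair. Let $\tau(G)$ be the least number of edges whose deletion leaves no witness.

\begin{theorem}\label{general}
Let $\e,\xi>0$ and $d\geq 2$. For sufficiently large $n$, there is a randomised algorithm making at most $\xi n$ queries which, given a digraph $G$ with $n$ vertices, maximum degree at most $d$ and $\tau(G)\geq\e n$, finds a witness with probability at least $2/3$.
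\end{theorem}

The standard way to find a short cycle, due to Seymour~\cite{Sey}, is to pass to an expanding subgraph and grow an out-ball and an in-ball until they are so large that they meet. We cannot afford to look at sets of this size. Montgomery~\cite{Mon} avoided large sets for a different reason, when removing a factor of $\log\log n$ from the bound of Shapira and Sudakov~\cite{SS} for small minors. He asked only that small and medium sets expand, grew very many sets, and built the minor from a subfamily which intersected suitably.

We take the same route. We pass to a subgraph in which sets of bounded size expand, and grow $\theta n$ random seeds into sets of size at most $\theta^{-2/3}$, for a small constant $\theta$. Together these cover very little of the digraph. However, if the digraph has a hidden partition into parts of size at most $\theta n$, then a similar set grown from a typical vertex meets many of those grown from its own part. This lets us sort the seeds into groups and explore the region around a single group. Larger parts can be arranged to mix well, and are handled by random walks. Two new difficulties are that the subgraph must be computable from a few queries, and that we must recognise a good way to sort the seeds without exploring the regions it defines.

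Section~\ref{sexp} contains our notation and finds the subgraph. Section~\ref{slarge} deals with large parts. In Section~\ref{sclouds} we expand the seeds, and in Section~\ref{sgroups} we group them and use the groups to find a witness. The three theorems are proved in Section~\ref{sproofs}, and Section~\ref{sremarks} discusses what remains open.

Large quantities such as $\theta n$ and $\theta^{-2/3}$ are treated as integers where rounding does not affect the argument.

\section{Notation and Graph Expansion}\label{sexp}

\subsection{Basic Notation}
Fix $0<\e\leq1$ and $d\geq2$, and let $K=\lceil 4d/\e\rceil$. All constants may depend on $\e$ and $d$. The digraph $G$ has vertex set $V$, with $|V|=n$. It has no loops or repeated edges, though both $uv$ and $vu$ may be edges. Degrees, neighbours, distances, connected sets and components ignore the directions of edges. The ball of radius $r$ around $S$ in $G$ is $B^r(S)$, and in a subgraph $H$ it is $B^r_H(S)$. Note that $|B^r(v)|\leq d^{r+1}$.

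Subgraphs are spanning, except for induced subgraphs $H[X]$. We write $e_H(A,B)$ for the number of edges of $H$ directed from $A$ to $B$, and $\partial_H(S)$ for the number with exactly one end in $S$. For a matrix $M$ we let $M(A,B)=\sum_{u\in A,v\in B}M(u,v)$. The norm $\|\cdot\|$ is the $\ell_1$-norm, and logarithms are natural.

We use two properties of $\tau$ throughout. Deleting an edge lowers it by $0$ or $1$. If $A,B$ partition the vertices of $H$ and $e_H(B,A)=0$, then no closed walk meets both sets, so $\tau(H)=\tau(H[A])+\tau(H[B])$.

\subsection{Local Rules}
Give each vertex an independent, uniformly random, infinite string of bits as its \emph{label}. The algorithm generates these bits as it needs them. Choose $b(k)$ so that $d^{4k+2}2^{-b(k)}\leq 2^{-k}/10k$. The labels are \emph{good} if, for every $k\geq 1$, there are at most $n/k$ vertices $v$ for which two labels in $B^{2k}(v)$ agree in their first $b(k)$ bits. By Markov's inequality and a union bound, they are good with probability at least $9/10$.

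The \emph{$r$-view} of an edge $uv$ is the isomorphism type of $G[B^r(u)]$, together with the distinguished edge $uv$, the marked pairs inside the ball, and the first $r$ bits of each label. An \emph{$r$-rule} maps each possible $r$-view to a fraction $a/b$ with integers $0\leq a\leq r$ and $1\leq b\leq r$. The number of $r$-rules is finite, and we denote it by $\Gamma(r)$. A function on $E(G)$ is \emph{$r$-local} if it is given by an $r$-rule, and a subgraph is $r$-local if its indicator function is. Given the rule, we can evaluate it on all the edges at a vertex with $d^{r+2}$ queries.

We will only need to know that suitable rules exist, as the algorithm will try all of them.

\subsection{Stable Subgraphs}
For a function $F$ on edges, let $\ex_F(v)$ be its sum over the edges entering $v$ minus its sum over the edges leaving $v$.

\begin{defn}
A subgraph $H$ is \emph{$k$-stable}, with \emph{flow} $F:E(H)\to[1,K]$, if
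\begin{itemize}
\item[(S1)] $\|\ex_F\|\leq n/k$, and
\item[(S2)] there is a set $Z$, with $|Z|\leq 3n/k$, so that each set $S\subset V\setminus Z$ of at most $k$ vertices, none isolated in $H$, has $\partial_H(S)\geq|S|/K$.
\end{itemize}
\end{defn}

We set $F=0$ outside $E(H)$. To find a stable subgraph we repeatedly remove whatever obstructs these conditions, as in the search for an expander in~\cite{Mon,SS}. For (S1) we use a local form of Hoffman's circulation theorem, proved by the perceptron argument. The local removal of small sets for (S2) is in the spirit of~\cite{HKNO}.

\begin{lemma}\label{stable}
For all integers $r,k\geq 1$ there is an integer $R=R(r,k)\geq r$ for which the following holds. Suppose the labels are good and that $G[B^k(v)]$ contains a witness for at most $n/k$ vertices $v$. Then each $r$-local subgraph $H$ has an $R$-local $k$-stable subgraph $H'$, with an $R$-local flow, such that
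\begin{equation}\label{loss}
\tau(H)-\tau(H')\leq \frac2K\big(e(H)-e(H')\big).
\end{equation}
\end{lemma}
\begin{proof}
We show that either $H$ is $k$-stable with a local flow, or it has a local subgraph $H'$ satisfying (\ref{loss}) with at least $c_kn$ fewer edges. Here $c_k>0$ depends only on $k$, and `local' means $r'$-local for some $r'$ depending only on $r$ and $k$. Iterating this proves the lemma, as the second case can occur at most $d/c_k$ times.

Let $T=2(Kdk)^2$ and let $h_0=0$ on $V$. For $1\leq s\leq T$ and $uv\in E(H)$, let $F_s(uv)=1$ if $h_{s-1}(v)\geq h_{s-1}(u)$ and $F_s(uv)=K$ otherwise, and set $h_s=h_{s-1}+\ex_{F_s}$. Each $h_s(v)$ is an integer of absolute value at most $KdT$, and is determined by the edges of $H$ within distance $T$ of $v$. Writing $A_j=\{v:h_{s-1}(v)\leq j\}$ and $B_j=V\setminus A_j$, we have
\begin{align*}
\langle h_{s-1},\ex_{F_s}\rangle&=\sum_{uv\in E(H)}F_s(uv)\big(h_{s-1}(v)-h_{s-1}(u)\big)\\
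&=\sum_{j=-KdT}^{KdT-1}\big(e_H(A_j,B_j)-Ke_H(B_j,A_j)\big).
\end{align*}
If this exceeds $n$ for some $s$, then the term for some $j$ exceeds $n/2KdT$. Delete all the edges between $A_j$ and $B_j$. With $s$ and $j$ built into the rule, the resulting subgraph is local. It has lost at least $n/2KdT$ edges, while $\tau$ has fallen by at most $e_H(B_j,A_j)\leq e_H(A_j,B_j)/K$, as required.

Otherwise, $\|h_s\|_2^2\leq\|h_{s-1}\|_2^2+2n+K^2d^2n$ for each $s$, so $\|h_T\|_2^2\leq 2K^2d^2Tn$. The local function $F=\frac1T\sum_sF_s$ then has $\|\ex_F\|\leq\sqrt n\|h_T\|_2/T\leq n/k$, giving (S1).

Call a set $S$ a \emph{trap} if it is connected in $H$, consists of at most $k$ non-isolated vertices, and has $\partial_H(S)<|S|/K$. Let $Z$ be the union of the traps. If $|Z|\leq 3n/k$ then (S2) holds, by splitting a given set $S$ into the components of $H[S]$.

Suppose then $|Z|>3n/k$, and truncate the labels to $b=b(k)$ bits. Call a trap $S$ \emph{clean} if $G[S]$ contains no witness and the labels in $B^k(S)$ are distinct. By our two assumptions, at least $n/k$ vertices lie in clean traps. There are at most $2^{bk}$ possibilities for the set of labels on a trap, so the clean traps with some fixed set of labels cover at least $n/(k2^{bk})$ vertices. These traps are disjoint, for if $S$ meets $S'$ then $S'\subset B^k(S)$, and so $S'=S$. Delete every edge meeting one of them, which gives a local subgraph. We have deleted at least $\sum|S|/2$ edges, while $\tau$ has fallen by at most $\sum\partial_H(S)\leq\sum|S|/K$, as required.
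\end{proof}

\section{Paths in Large Parts}\label{slarge}
Given $F:E(H)\to[1,K]$, define a matrix $Q$ on $V$ as follows. For $u\neq v$ let $Q(u,v)=F(uv)/2Kd$ if $uv\in E(H)$, and $Q(u,v)=0$ otherwise. Let $Q(u,u)$ be as large as possible subject to row $u$ and column $u$ each having sum at most $1$. Then $Q(u,u)\geq1/2$, and row $u$ has sum at least $1-|\ex_F(u)|$. We regard $Q$ and its transpose as random walks, which stop with the missing probability.

To \emph{search from $x$ to $y$ with $F$}, run $2n^{2/3}$ independent walks from $x$ using $Q$, and as many from $y$ using $Q^{\mathsf T}$, each for $\log^2n$ steps. The search \emph{succeeds} if some vertex is visited by walks of both kinds. It has then found a directed path from $x$ to $y$.

We will partition $V$ so that most searches within a large part succeed. On each large part, a power of $Q$ will have the following property.

\begin{defn}
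Let $M$ be a non-negative matrix on a set $X$ of size $m$, with row and column sums at most $1$. It is \emph{$\alpha$-uniform} if, for all $f,g:X\to[0,1]$,
\[
\big|f^{\mathsf T}Mg-\|f\|\|g\|/m\big|\leq5\alpha m.
\]
\end{defn}

\begin{prop}\label{double}
Let $0<\eta\leq10^{-3}$, $\alpha=\eta^2/2000$ and $m\geq 16/\eta$. If $M$ is an $\alpha$-uniform matrix on a set $X$ of size $m$, then there is a set $X'\subset X$ with $|X\setminus X'|\leq\eta m$ and the following property. For all $x,y\in X'$ there are $a,b\leq2\log m+1$ so that at least $\alpha m$ vertices $z$ have both $M^a(x,z)\geq\alpha m^{-1.01}$ and $M^b(z,y)\geq\alpha m^{-1.01}$.
\end{prop}
\begin{proof}
Let $\ell(S)=2|S|-M(S,X)-M(X,S)$. This is non-negative and additive, with $\ell(X)\leq10\alpha m$. Take a largest set $T$, possibly empty, with $|T|\leq\eta m/2$ and $M(T,T)+\ell(T)\geq\eta|T|$. Uniformity gives $\eta|T|\leq\eta|T|/2+15\alpha m$, so in fact $|T|\leq\eta m/4$. Let $X'=X\setminus T$. By maximality, each $S\subset X'$ with $|S|\leq\eta m/4$ has
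\[
M(S,S)+M(S,T)+M(T,S)+\ell(S)\leq\eta|S|.
\]
Taking $|S|=1$ shows that the restriction $M'$ of $M$ to $X'$ has row and column sums at least $1-\eta$.

Suppose $f:X'\to[0,1]$ has norm $\mu$, with $1\leq\mu\leq\eta m/16$. Let $h=f^{\mathsf T}M'$ and $B=\{v:h(v)>1/2\}$, so that $\|h\|\geq(1-\eta)\mu$ and $|B|\leq2\mu$. If $A$ consists of the $\lceil\mu\rceil$ vertices $u$ with the largest values of $M'(u,B)$, then
\[
\sum_{v\in B}h(v)\leq M'(A,B)\leq\eta|A\cup B|\leq4\eta\mu.
\]
The function equal to $0$ on $B$ and to $2h$ elsewhere thus takes values in $[0,1]$, and has norm at least $2(1-5\eta)\mu\geq1.99\mu$.

Start from the indicator of $x$ and repeat this until the norm exceeds $\eta m/16$. If it takes $t$ steps then $1.99^t\leq m$, so $t\leq2\log m$ and $2^t\leq m^{1.01}$. We obtain $f:X\to[0,1]$ with $\|f\|\geq\eta m/16$ and $f(z)\leq m^{1.01}M^t(x,z)$ for all $z$. Using $M^{\mathsf T}$, we similarly obtain $b\leq 2\log m$ and $g:X\to[0,1]$ with $\|g\|\geq\eta m/16$ and $g(z)\leq m^{1.01}M^b(z,y)$.

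Now $f^{\mathsf T}Mg\geq\eta^2m/256-5\alpha m\geq2\alpha m$. Both $f^{\mathsf T}M$ and $g$ take values in $[0,1]$, so there are at least $\alpha m$ vertices at which both are at least $\alpha$. Take $a=t+1$.
\end{proof}

\begin{lemma}\label{large}
Let $0<\eta\leq10^{-3}$ and $0<\theta<1$. There is some $k_0(\eta,\theta)$ so that the following holds for $k\geq k_0(\eta,\theta)$ and sufficiently large $n$. If $H$ is $k$-stable with flow $F$, then $V$ has a partition such that
\begin{itemize}
\item at most $\eta n$ edges of $H$ join different parts, and
\item each part $X$ with $|X|>\theta n$ has a subset $X'$, with $|X\setminus X'|\leq\eta|X|$, so that for all $x,y\in X'$ the search from $x$ to $y$ with $F$ succeeds with probability $1-o(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\alpha=\eta^2/2000$, $I=\lceil1/\alpha\theta\rceil$ and $\gamma_I=\eta$. For $i=I,\ldots,1$ in turn, let
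\[
s_i=\lceil4Kd^2/(\alpha\gamma_i)^2\rceil\quad\text{and}\quad\gamma_{i-1}=\alpha\theta/2s_i\leq\gamma_i/2.
\]
Let $k_0=1/\gamma_0$. Say $A\subset X$ is \emph{balanced} in $X$ if $\alpha|X|\leq|A|\leq(1-\alpha)|X|$.

Begin with the single part $V$. When there are $i$ parts, if some part $X$ with $|X|>\theta n$ has a balanced subset $A$ with $\partial_{H[X]}(A)<\gamma_in$, then split $X$ into $A$ and $X\setminus A$. Every part has more than $\alpha\theta n$ vertices, so this stops with $i\leq I$ parts. At most $(\gamma_1+\dots+\gamma_{i-1})n\leq\eta n$ edges join different parts.

Take a part $X$ with $m=|X|>\theta n$, let $s=s_i$, and let $Q_X$ be the restriction of $Q$ to $X$. We claim that $M=Q_X^s$ is $\alpha$-uniform. The entries of $Q_X$ sum to $m-\Delta$, where by (S1)
\[
\Delta\leq(\gamma_0+\dots+\gamma_{i-1})n\leq2\gamma_{i-1}n\leq\alpha m/s.
\]
Increase these entries to obtain a doubly stochastic matrix $D$. Then $D^s-M$ is non-negative and its entries sum to at most $s\Delta\leq\alpha m$. It thus suffices to show that $\|D^sg-\bar g\|\leq4\alpha m$ whenever $g:X\to[0,1]$ has mean $\bar g$.

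For any function $h$ on $X$ we have
\begin{align*}
\|h\|_2^2-\|Dh\|_2^2&=\sum_u\sum_{\{v,w\}}D(u,v)D(u,w)(h(v)-h(w))^2\\
&\geq\frac1{4Kd}\sum_{uv\in E(H[X])}(h(u)-h(v))^2.
\end{align*}
The left hand side is at most $n/s$ for $h=D^jg$ and some $j<s$. For this $h$, the Cauchy--Schwarz inequality gives
\[
\int_0^1\partial_{H[X]}(\{h>z\})\,dz=\sum_{uv\in E(H[X])}|h(u)-h(v)|\leq2dn\sqrt{K/s}\leq\alpha\gamma_in.
\]
As the splitting has stopped, the values $z$ for which $\{h>z\}$ is balanced have measure at most $\alpha$. Therefore, if $z_0$ is a median of $h$,
\[
\|h-z_0\|=\int_0^1\min\big\{|\{h>z\}|,|\{h\leq z\}|\big\}\,dz\leq2\alpha m.
\]
The mean of $h$ is $\bar g$, so $\|D^sg-\bar g\|\leq\|h-\bar g\|\leq4\alpha m$, proving the claim.

Take $X'$ from Proposition~\ref{double}, and let $x,y\in X'$. There are times $sa,sb\leq\log^2n$ and at least $\alpha\theta n$ vertices $z$ with $Q^{sa}(x,z),Q^{sb}(z,y)\geq\alpha n^{-1.01}$. Suppose the number of walks of each kind were an independent Poisson variable with mean $n^{2/3}$. The numbers of walks of each kind at these vertices at the respective times would be independent Poisson variables, with means at least $\alpha n^{-0.35}$. The search would then fail with probability at most $(1-\alpha^2n^{-0.7}/4)^{\alpha\theta n}=o(1)$. With probability $1-o(1)$ this uses at most $2n^{2/3}$ walks of each kind, so the lemma follows.
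\end{proof}

\section{Constants and the Expansion of Many Sets}\label{sclouds}
The small parts are harder to deal with. Each is small enough to read, but we do not know where it is. Moreover, we will only have affordable access to a subgraph in which a constant proportion $\beta$ of the edges may run between the parts, where $\beta$ is much larger than $\theta$. The walks we use will therefore usually leave the part in which they start. In this section we show that enough of them stay.

\subsection{Variables and dependence}
The following constants depend only on $\e$ and $d$:
\[
\lambda=\frac{\e}{60d},\quad J=\Big\lceil\frac1\lambda\Big\rceil,\quad\zeta=\frac{\lambda^2}{10d},\quad\phi=\frac1{2Kd},
\]
\[
c=\frac{\zeta^2}{240d^2\log d},\quad\beta=\frac{c\zeta\phi^2}{48d}.
\]
Note that $c\leq1/20$ and $\beta\leq\zeta\leq 10^{-3}$. In this section and the next, $\theta$ is sufficiently small in terms of these constants, and $n$ is sufficiently large in terms of $\theta$. An event holds \emph{with high probability} if its probability tends to $1$ as $\theta\to0$, for $n\geq n_0(\theta)$. Let
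\[
\rho=\theta^c,\quad\omega=\theta^{1/3},\quad N=\theta n,\quad W=\theta^{-2/3},\quad t=24\phi^{-2}\log(1/\theta),
\]
so that $NW=\omega n$.

\begin{defn}
A set $U\subset V$ is \emph{$\theta$-fragmented} in a subgraph $H$ if
\begin{itemize}
\item[(F1)] each component of $H[U]$ has at most $\theta n$ vertices,
\item[(F2)] at most $\beta n$ vertices outside $U$ have a neighbour in $U$ in $H$, and
\item[(F3)] each $S\subset U$ with $|S|\leq\theta^{-3}$ has $\partial_H(S)\geq|S|/K$.
\end{itemize}
\end{defn}

Until the end of Section~\ref{sgroups}, we fix such $H$ and $U$. Queries are made to $H$, and the algorithm does not know $U$. Let $P$ be the random walk which crosses each edge of $H$ at its current vertex with probability $1/2d$, regardless of direction, and otherwise stays still. Let $M$ be the restriction of $P$ to $U$. Both matrices are symmetric and positive semidefinite.

\subsection{Expanding one vertex}
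The first part of the next proposition is proved by the method of Lov\'asz and Simonovits~\cite{LS}.

\begin{prop}\label{spread}
Every entry of $M^t$ is at most $\theta^2$. Furthermore, all but at most $\zeta n$ vertices $v\in U$ have $M^{2t}(v,U)\geq\rho$.
\end{prop}
\begin{proof}
Fix $x\in U$. For real $j\geq0$, let $C_s(j)$ be the maximum of $\sum_uw_uM^s(x,u)$ over weights $w_u\in[0,1]$ with sum at most $j$. This is concave in $j$ and linear between integers. We show by induction on $s$ that
\[
C_s(j)\leq(1-\phi^2/8)^s\sqrt j+\theta^3j.
\]
This holds for $s=0$. As the right hand side is concave and increasing, and $C_{s+1}\leq 1$, in the inductive step we need only consider integers $1\leq j\leq\min\{\theta^{-3},|U|\}$.

Let $A$ and $B$ index the $j$ largest entries of $M^s(x,\cdot)$ and $M^{s+1}(x,\cdot)$ respectively. By (F3), $M(A,A)$ and $M(B,B)$ are at most $(1-\phi)j$. As $M$ is positive semidefinite, so is $a=M(A,B)$. The weights $w_u=M(u,B)$ sum to $a$ on $A$ and to at most $j-a$ elsewhere. Using concavity twice,
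\begin{align*}
C_{s+1}(j)&\leq C_s(a)+C_s(2j-a)-C_s(j)\leq\tfrac12\big(C_s(a)+C_s(2j-a)\big)\\
&\leq\tfrac12\big(C_s((1-\phi)j)+C_s((1+\phi)j)\big).
\end{align*}
The induction is completed by $\sqrt{1-\phi}+\sqrt{1+\phi}\leq2-\phi^2/4$. Hence $C_t(1)\leq2\theta^3\leq\theta^2$.

For the second part, make $M$ stochastic by increasing its diagonal. By (F2) this changes at most $d\beta n$ entries, each by a factor of at most $2$. Let $\nu$ count the visits of the new walk to the corresponding vertices at times $0,\ldots,2t-1$. By Jensen's inequality, $M^{2t}(v,U)\geq\E_v2^{-\nu}\geq2^{-\E_v\nu}$, where $\E_v$ refers to the walk started at $v$. The new walk is symmetric, so $\sum_{v\in U}\E_v\nu\leq2td\beta n$. Thus all but at most $\zeta n$ vertices have $\E_v\nu\leq2td\beta/\zeta=\log(1/\rho)$.
\end{proof}

\subsection{Expanding many seeds}
Choose \emph{seeds} $x_1,\ldots,x_N\in V$ independently and uniformly, and run $W$ independent walks of length $t$ from each, using $P$. This takes at most $\omega tn$ queries. Let $Y_a$ be the set of vertices which are the endpoint of a walk from the $a$th seed, but of no walk from another seed. For $A\subset[N]$ and $v\in V$, let
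\[
Y(A)=\bigcup_{a\in A}Y_a\quad\text{and}\quad p(v,A)=P^t(v,Y(A))/\omega.
\]
The sets $Y_a$ are disjoint, so $p(v,\cdot)$ is additive. As $P$ is symmetric,
\begin{equation}\label{mass}
\sum_{v\in V}p(v,A)=|Y(A)|/\omega\leq|A|/\theta.
\end{equation}

A \emph{grouping} is a sequence of $1/\theta$ disjoint subsets of $[N]$, called \emph{groups}, each of size at most $3\theta N$. By (F1), we can greedily distribute the components of $H[U]$ among sets $U_1,\ldots,U_{1/\theta}$, each of size at most $2\theta n$. Let $A_i^*=\{a:x_a\in U_i\}$, and write $A^*(v)=A_i^*$ for $v\in U_i$.

\begin{lemma}\label{seeds}
With high probability, the sets $A_i^*$ form a grouping and all but at most $2\zeta n$ vertices $v\in U$ have $p(v,A^*(v))\geq\rho/2$.
\end{lemma}
\begin{proof}
The first statement follows from the law of large numbers. For the second, fix $v\in U$ with $M^{2t}(v,U)\geq\rho$. Give a walk \emph{weight} $M^t(y,v)/\omega$ if it lies entirely in $U$ and ends at $y$, and weight $0$ otherwise.

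Each weight has expectation $M^{2t}(v,U)/\omega n$, so the expected total weight lies between $\rho$ and $1$. By Proposition~\ref{spread}, the walks from any one seed have total weight at most $W\theta^2/\omega=\theta$. Different seeds are independent, so the total weight has variance at most $\theta$.

Call a walk in $U$ \emph{spoilt} if it shares its endpoint with a walk from another seed, or with another walk from its own seed which lies in $U$. Given the walk, this has probability at most $NW/n+W\theta^2\leq2\omega$. The spoilt walks thus have expected total weight at most $2\omega$.

A walk of positive weight starts in the component of $H[U]$ containing $v$. The unspoilt walks of positive weight therefore end at distinct vertices of $Y(A^*(v))$, and their total weight is at most $p(v,A^*(v))$. By the inequalities of Chebyshev and Markov, $p(v,A^*(v))<\rho/2$ with probability at most $16\theta/\rho^2+8\omega/\rho$, which tends to $0$ with $\theta$. Hence, with high probability, this happens for at most $\zeta n$ such vertices $v$. Proposition~\ref{spread} accounts for the remaining vertices.
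\end{proof}

\section{Plans and Witnesses}\label{sgroups}
Fix seeds and walks for which the conclusion of Lemma~\ref{seeds} holds. If we knew the sets $A_i^*$, we could find most of $U_i$ by running further walks from $Y(A_i^*)$. Instead we will score every possible grouping. There are only $\exp(O(\theta n\log(1/\theta)))$ of them, so one sample of $\theta^{9/10}n$ vertices serves for all. Testing every guess against a common sample is a familiar device in property testing~\cite{GGR,GuR}. The work lies in finding a score which can be evaluated at a vertex with far fewer than $1/\theta$ queries.

A \emph{plan of order $j$} is a sequence of $j$ groupings. We regard its $j/\theta$ groups as distinct, even if some coincide as sets.

\begin{defn}
A plan is \emph{useful} if there are disjoint sets $C_A\subset U$, one for each of its groups $A$, so that $p(v,A)\geq\rho/8$ for all $v\in C_A$, and all but at most $3d\lambda n$ edges of $H[U]$ lie within one of the sets $C_A$.
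\end{defn}

\subsection{Finding a useful plan}
Our score comes from the labelling relaxation of Kleinberg and Tardos~\cite{KT}. Suppose each vertex $v$ has a finite list of symbols, which includes the symbol $0$. An \emph{assignment} $x$ gives each $v$ a probability distribution $x_v$ on its list, and we let
\[
\cost(x)=\sum_{uv\in E(H)}\|x_u-x_v\|+\lambda\sum_{v\in V}x_v(0).
\]
The minimum cost is at most $\lambda n$, as we may use $0$ everywhere. When the lists are short, a nearly optimal assignment can be computed locally.

\begin{prop}\label{localLP}
If every list has size at most $\rho^{-3}$, then there is an assignment $x$, with cost within $\zeta n$ of the minimum, in which each $x_v$ is computed from the lists and edges at the vertices of $B_H^q(v)$, where $d^q=\theta^{-1/10}$.
\end{prop}
\begin{proof}
The choice of $c$ gives $q=8d^2\zeta^{-2}\log(\rho^{-3})$. Let $\kappa=\zeta/4d^2$ and let $x^1_v$ be uniform on the list of $v$. Given $x^s$, define for each symbol $A$
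\[
g^s_v(A)=\lambda\mathbf 1_{A=0}+\sum_{u}\sgn\big(x_v^s(A)-x_u^s(A)\big),
\]
where the sum has a term for the other end $u$ of each edge at $v$. Let $x_v^{s+1}(A)$ be proportional to $x_v^s(A)\exp(-\kappa g_v^s(A))$. Grouping the terms by edges shows that $\sum_v\langle g_v^s,y_v\rangle\leq\cost(y)$ for each assignment $y$, with equality when $y=x^s$.

We use the regret bound for exponential weights~\cite[Theorem 2.2]{CL}: over $q$ rounds, with step size $\kappa$, at most $\ell$ options and losses in an interval of length $L$, the total loss exceeds that of any fixed distribution by at most $(\log\ell)/\kappa+\kappa L^2q/8$. Here $|g_v^s(A)|\leq2d$, so for each $v$ and $y$
\[
\sum_{s=1}^q\langle g_v^s,x_v^s-y_v\rangle\leq\frac{\log(\rho^{-3})}{\kappa}+2\kappa d^2q=\zeta q.
\]
Summing over $v$ gives $\frac1q\sum_s\cost(x^s)\leq\cost(y)+\zeta n$. As the cost is convex, we may take $x=\frac1q\sum_sx^s$.
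\end{proof}

The symbol $0$ is intended for the vertices outside $U$. To stop it being used much inside $U$, we will find a plan which cannot be improved much by adding one more grouping.

\begin{lemma}\label{plans}
With at most $d^2t\theta^{3/10}n$ further queries, we can find plans $\sigma_1,\ldots,\sigma_J$, each of order at most $J$, so that with high probability one of them is useful.
\end{lemma}
\begin{proof}
A \emph{sample} consists of $\theta^{-1/2}$ independent walks of length $t$ from every vertex. Given a sample, let $\hat p(v,A)$ be the proportion of the walks from $v$ which end in $Y(A)$, divided by $\omega$. This has mean $p(v,A)$ and variance at most $\theta^{1/6}p(v,A)$.

A sample and a plan $\sigma$ of order at most $J+1$ determine lists as follows. If $\hat p(v,[N])>1/\rho$, then the list of $v$ is $\{0\}$. Otherwise, it consists of $0$ and the groups $A$ of $\sigma$ with $\hat p(v,A)\geq\rho/4$. Each list has size at most $1+4(J+1)/\rho^2\leq\rho^{-3}$. Let $\val(\sigma)$ be the expectation, over the sample, of the minimum cost of an assignment.

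Say $v$ is \emph{accurate for $\sigma$} if $\hat p(v,[N])\leq1/\rho$ and $|\hat p(v,A)-p(v,A)|\leq\rho/8$ for each group $A$ of $\sigma$. By (\ref{mass}), $\sum_vp(v,[N])\leq n$. The inequalities of Markov and Chebyshev thus show that the expected number of inaccurate vertices is at most
\begin{equation}\label{accurate}
\big(\rho+64(J+1)\theta^{1/6}/\rho^2\big)n\leq\zeta n.
\end{equation}

We first estimate $\val(\sigma)$ for all plans of order at most $J$ at once. Pick a uniform vertex $v$, query $B_H^{q+1}(v)$, and generate a fresh sample at the vertices of this ball only. This takes at most $d^{q+2}\theta^{-1/2}t=d^2t\theta^{-3/5}$ queries. For every plan we can now compute, with no more queries, the number
\[
\frac12\sum_u\|x_u-x_v\|+\lambda x_v(0)\in[0,2d],
\]
where $x$ is the assignment from Proposition~\ref{localLP} and the sum is over the edges at $v$. Its expectation lies between $\val(\sigma)/n$ and $\val(\sigma)/n+\zeta$.

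Repeat this $\theta^{9/10}n$ times independently and take the average. For a given plan, Hoeffding's inequality shows that the average is within $\zeta$ of its expectation, except with probability $2\exp(-\zeta^2\theta^{9/10}n/2d^2)$. There are at most $J(1+1/\theta)^{J\theta n}$ plans to consider, so with high probability this holds for all of them. Assume that it does. For $1\leq j\leq J$, let $\sigma_j$ be a plan of order $j$ with the least average. If $m_j$ denotes the least value of a plan of order $j$, then $\val(\sigma_j)\leq m_j+3\zeta n$.

As $m_1\leq\lambda n$ and $m_{J+1}\geq0$, some $j\leq J$ has $m_j\leq m_{j+1}+\lambda^2n$. We claim that $\sigma=\sigma_j$ is useful. Let $\sigma^+$ be $\sigma$ followed by the grouping $(A_i^*)$, so that
\begin{equation}\label{noimprove}
\val(\sigma)\leq\val(\sigma^+)+(\lambda^2+3\zeta)n.
\end{equation}
Take a random sample, and let $x$ now be an assignment of minimum cost for $\sigma$. Let $U'$ be the set of vertices $v\in U$ which are accurate for $\sigma^+$ and have $p(v,A^*(v))\geq\rho/2$. By Lemma~\ref{seeds} and (\ref{accurate}), $\E|U\setminus U'|\leq3\zeta n$.

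For each $v\in U'$, the group $A^*(v)$ is on the list of $v$ for $\sigma^+$. Moving the probability $x_v(0)$ to this group, for every $v\in U'$, thus gives an assignment for $\sigma^+$. Adjacent vertices of $U'$ use the same new group, so the only edges whose cost changes are those with exactly one end in $U'$. By (F2) there are at most $d(\beta n+|U\setminus U'|)$ of these, and each costs at most $2$. Taking expectations and using (\ref{noimprove}),
\begin{equation}\label{fewzeros}
\lambda\,\E\sum_{v\in U'}x_v(0)\leq(\lambda^2+3\zeta+8d\zeta)n\leq2\lambda^2n.
\end{equation}

Finally, we round $x$ as in~\cite{KT}. Take an infinite sequence of independent pairs $(A,z)$, where $A$ is uniform among $0$ and the groups of $\sigma$, and $z$ is uniform in $[0,1]$. Let $\chi(v)$ be the symbol in the first pair with $z<x_v(A)$. Then $\chi(v)$ has distribution $x_v$. Considering the first pair accepted by either $u$ or $v$ shows that $\chi(u)\neq\chi(v)$ with probability at most $\|x_u-x_v\|$.

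For each group $A$ of $\sigma$, let $C_A=\{v\in U':\chi(v)=A\}$. Each $v\in C_A$ is accurate and has $A$ on its list, so $p(v,A)\geq\rho/8$. If an edge $uv$ of $H[U]$ lies within none of these sets, then $\chi(u)\neq\chi(v)$, or it meets $U\setminus U'$, or it meets a vertex of $U'$ given the symbol $0$. As $\cost(x)\leq\lambda n$, by (\ref{fewzeros}) the expected number of such edges is at most $(\lambda+3d\zeta+2d\lambda)n\leq3d\lambda n$. Some outcome therefore shows that $\sigma$ is useful.
\end{proof}

\subsection{Constructing a witness from a plan}
\begin{lemma}\label{small}
For sufficiently small $\theta>0$, and sufficiently large $n$ based on $\theta$, there is an algorithm making at most $\theta^{1/4}n$ queries to a subgraph $H$ with the following property. If $H$ has a $\theta$-fragmented set $U$ with $\tau(H[U])\geq\e n/4$, then it finds a witness with probability at least $9/10$.
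\end{lemma}
\begin{proof}
Expand the seeds, and find $\sigma_1,\ldots,\sigma_J$ using Lemma~\ref{plans}. From each of these plans choose $\rho^{-2}$ groups independently and uniformly. For each chosen group $A$, run $\rho^{-2}/\omega$ new walks of length $t$ from every vertex of $Y(A)$, and query their endpoints. Output a witness if there is one among the edges seen.

By (\ref{mass}), $|Y(A)|/\omega\leq3\theta n$ for each group $A$. Whatever $H$ is, the number of queries is thus at most
\[
\big(t\theta^{1/3}+d^2t\theta^{3/10}+3J(t+1)\theta\rho^{-4}\big)n\leq\theta^{1/4}n.
\]

Suppose $U$ is as stated. By Lemmas~\ref{seeds} and~\ref{plans}, with high probability one of our plans is useful. For its sets $C_A$,
\[
\sum_A\tau(H[C_A])\geq\e n/4-3d\lambda n=\e n/5.
\]
Call a group $A$ \emph{rich} if $\tau(H[C_A])>\e|C_A|/10$. The rich groups contribute at least $\e n/10$ to this sum. By (\ref{mass}) we have $|C_A|\leq24\theta n/\rho$, so each contributes at most $24d\theta n/\rho$. As the plan has at most $J/\theta$ groups, a proportion at least $\e\rho/240dJ$ of them are rich. With high probability, then, we choose a rich group $A$.

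The probability that no new walk from $Y(A)$ ends at a given vertex $v\in C_A$ is at most $\exp(-\rho^{-2}p(v,A))\leq\exp(-1/8\rho)$. By Markov's inequality, with high probability we query all but at most $\e|C_A|/10d$ vertices of $C_A$. The others meet fewer than $\tau(H[C_A])$ edges, so the queried vertices span a witness.
\end{proof}

\section{Proofs of Theorems \ref{cycles}, \ref{twosat} and \ref{general}}\label{sproofs}
There is one circularity left to resolve. To use Lemma~\ref{small}, we must take $\theta$ small compared with the cost of simulating a query to $H$. Yet $H$ should be $k$-stable with $k$ large compared with $1/\theta$, which makes that cost high. As in the strong regularity lemma~\cite{AFKS}, we take a long sequence of subgraphs and find two consecutive terms which are nearly equal. We use the stability of the second, while applying Lemma~\ref{small} to the first. This is why $\beta$ had to be independent of $\theta$.

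\begin{proof}[Proof of Theorem \ref{general}]
We may assume $\e\leq1$. Let $\eta=\beta/5$, so that $\eta\leq\min\{10^{-3},\e/16d\}$, and let $I=\lceil d/\eta\rceil$ and $r_1=1$. For $i=1,\ldots,I$ in turn, choose $\theta_i$ small enough for Lemma~\ref{small} and so that
\[
\Gamma(r_i)d^{r_i+2}\theta_i^{1/4}\leq\xi/2I,
\]
choose an integer $k_i\geq\max\{\theta_i^{-3},3/\eta,k_0(\eta,\theta_i)\}$, and let $r_{i+1}=R(r_i,k_i)$. Let $k=\max_ik_i$. The algorithm carries out the following steps, and outputs any witness it has seen.
\begin{enumerate}
\item For $10k$ random vertices $v$, query all of $B^k(v)$.
\item For each $r_{I+1}$-rule with values in $\{0\}\cup[1,K]$, giving a function $F$ say, take $10/\eta$ random vertices $x$. For each marked pair $\{x,y\}$ containing one of them, search from $x$ to $y$ and from $y$ to $x$ with $F$.
\item For each $i\leq I$ and each $r_i$-rule with values in $\{0,1\}$, run the algorithm of Lemma~\ref{small}, with $\theta=\theta_i$, on the subgraph given by the rule.
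\end{enumerate}
The first two steps make $O(n^{2/3}\log^2n)$ queries to $G$ and the third makes at most $\xi n/2$, so for large $n$ the total is at most $\xi n$.

If $G[B^k(v)]$ contains a witness for more than $n/k$ vertices $v$, then the first step finds one with probability at least $1-e^{-10}$. Suppose otherwise. As $(9/10)^2>2/3$, it suffices to show that, given good labels, we find a witness with probability at least $9/10$.

Applying Lemma~\ref{stable} repeatedly gives $G=H_1\supset\dots\supset H_{I+1}$, where $H_{i+1}$ is $r_{i+1}$-local and $k_i$-stable, with an $r_{i+1}$-local flow. Fix $i\leq I$ with $e(H_i)-e(H_{i+1})\leq\eta n$. By (\ref{loss}),
\[
\tau(H_{i+1})\geq\e n-dn/K\geq3\e n/4.
\]
Apply Lemma~\ref{large} to $H_{i+1}$ with $\theta=\theta_i$. Call a part $X$ \emph{large} if $|X|>\theta_in$, and \emph{small} otherwise.

Let $V_0$ be the union of the marked pairs which lie within $X'$ for some large part $X$. If $|V_0|\geq\eta n$, then the second step, using the flow of $H_{i+1}$, finds a witness with probability at least $1-e^{-10}-o(1)$. Suppose then $|V_0|<\eta n$. Deleting the edges which meet $V_0$ or one of the sets $X\setminus X'$ destroys each witness within a large part, so
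\[
\sum_{X\text{ large}}\tau(H_{i+1}[X])\leq2d\eta n.
\]

Let $Z$ consist of the exceptional set in (S2) for $H_{i+1}$, the ends of the edges in $E(H_i)\setminus E(H_{i+1})$, and the ends of the edges of $H_{i+1}$ between different parts. Then $|Z|\leq5\eta n=\beta n$. Let $U$ be the set of vertices outside $Z$ which lie in small parts and are not isolated in $H_{i+1}$.

Each edge of $H_i$ meeting $U$ is an edge of $H_{i+1}$ within a small part, and so has both ends in $U\cup Z$. This gives (F1) and (F2) for $U$ in $H_i$, while (F3) follows from (S2). Thus $U$ is $\theta_i$-fragmented in $H_i$. Discarding the edges between parts, the large parts, and the edges meeting $Z$, we see that
\[
\tau(H_i[U])\geq\tau(H_{i+1})-\eta n-2d\eta n-5d\eta n\geq\e n/4.
\]
As $H_i$ is $r_i$-local, by Lemma~\ref{small} the third step finds a witness with probability at least $9/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
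Mark each pair of vertices joined by an edge of $G$. Every directed cycle is then a witness, and every witness contains a directed cycle, so $\tau(G)\geq\e n$. Apply Theorem~\ref{general}, letting $\xi$ tend to $0$ sufficiently slowly with $n$. For small $n$, query every vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twosat}]
Ignore tautologies and repeated copies of clauses, so that every assignment violates at least $\e n/d$ of the remaining clauses. Let $G$ be the digraph on the $2n$ literals with edges $\bar ab$ and $\bar ba$ for each clause $a\vee b$, where a unit clause has $a=b$, and mark the pairs $\{x,\bar x\}$. Then $G$ has maximum degree at most $d$, and a query to $G$ takes one query to the formula.

A 2-CNF formula is unsatisfiable exactly when this digraph has a closed walk through some literal and its negation~\cite{APT}, that is, a witness. Each edge comes from one clause, so deleting at most $\tau(G)$ clauses makes the formula satisfiable, and hence $\tau(G)\geq\e n/d$. As before, Theorem~\ref{general} finds a witness with $o(n)$ queries, and the clauses giving its edges are unsatisfiable.
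\end{proof}

\section{Final remarks}\label{sremarks}
Lemma~\ref{small} saves a power of $\theta$, and the searches in Section~\ref{slarge} save a power of $n$. Our final bound is much weaker because the cost of evaluating a rule is exponential in its radius, and because the choices of constants in Lemma~\ref{large} and Section~\ref{sproofs} are iterated. We do not know whether $n^{1-\delta}$ queries suffice, for some $\delta=\delta(\e,d)>0$. The algorithm also runs through exponentially many plans, so it does not give a tester with sublinear running time.

Chen, Randolph, Servedio and Sun~\cite{CRSS} conjectured that a cycle can be found with $o(n)$ queries even when only out-neighbours are revealed. Theorem~\ref{cycles} proves the bidirectional form of this statement, but not the conjecture itself. We used in-neighbours to evaluate the local rules and to run walks against the direction of the edges.

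\end{document}
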